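\documentclass[english]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\sA{{\mathcal A}}
\newcommand\sC{{\mathcal C}}
\newcommand\sF{{\mathcal F}}
\newcommand\sI{{\mathcal I}}
\newcommand\sL{{\mathcal L}}
\newcommand\sM{{\mathcal M}}
\newcommand\sO{{\mathcal O}}
\newcommand\sW{{\mathcal W}}
\newcommand\bC{{\mathbb C}}
\newcommand\bF{{\mathbb F}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bZ{{\mathbb Z}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Kos}{Kos}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
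\newtheorem{example}[theorem]{Example}

\title[A quantitative form of Hartshorne's conjecture]{Subvarieties with ample normal bundles and a quantitative form of Hartshorne's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction}

Let $Z$ be a projective variety of dimension $n$ over an algebraically closed field $k$, and let $X$ and $Y$ be subvarieties. For smooth $X,Y,Z$, Hartshorne [Ha70, III.4.5] made the following prediction.

\begin{conjecture} If the normal bundles $N_X$ and $N_Y$ are ample and $\dim X\ge\codim Y$, then $X$ meets $Y$.
\end{conjecture}

Over $\bC$, Peternell [Pe08, 1.2 and 3.6] proved this for every $X$ containing a very general point of $Z$, even without a condition on $N_X$. In complementary dimensions the conclusion is equivalent to $X\cdot Y\ge1$, by a theorem of Fulton and Lazarsfeld.

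This paper is about the size of $X\cdot Y$. We show that it is bounded below by a fixed multiple of the degree of $X$. Degrees refer to a very ample line bundle $\sO(1)$ on $Z$. A subvariety is called \emph{lci} if its ideal is locally generated by a regular sequence.

\begin{theorem}\label{main} Let $Y\subset Z$ be an lci subvariety of codimension $m\ge1$ with ample normal bundle. Then the union $B$ of all subvarieties of dimension $\ge m$ disjoint from $Y$ is closed, and there is an $\varepsilon>0$ with the following properties.
\begin{enumerate}
\item Every subvariety $X\not\subset B$ of dimension $\ge m$ satisfies
$$\deg(X\cdot Y)\ \ge\ \varepsilon\deg X.$$
\item Every lci subvariety $X$ of dimension $\ge m$ with nef normal bundle meets $Y$, and hence satisfies the same inequality.
\end{enumerate}
\end{theorem}

So there is a gap: the ratio $\deg(X\cdot Y)/\deg X$ is either $0$ or at least $\varepsilon$. The characteristic is arbitrary, $Z$ may be singular, and $X$ need not move. Conjecture 1.1 is contained in (2).

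Peternell asked whether the class of a submanifold with ample normal bundle is an interior point of the pseudo-effective cone. Voisin [Vo10] showed that it need not be. For the nef cone, Theorem \ref{main} gives a complete answer.

\begin{corollary}\label{cone} Let $Z$ be smooth and $Y$ as in (\ref{main}). Then $[Y]$ lies in the interior of the cone of nef classes of codimension $m$ if and only if $Y$ meets every $m$-dimensional subvariety.
\end{corollary}

In particular this applies to complex submanifolds which are ample in the sense of [Ot12]. For curves the corollary is due to Ottem [Ot16].

If a multiple of $X$ moves, as it does under Peternell's hypothesis, then $\varepsilon$ can be replaced by a universal constant. We measure the positivity of $N_Y$ by means of $\bQ$-twists.

\begin{theorem}\label{explicit} Let $Y$ be as in (\ref{main}), with $\dim Y\ge1$. Let $H$ be a nef $\bQ$-Cartier divisor on $Z$ such that $N_Y\langle-H\rangle$ is nef, and let $X$ be a subvariety of dimension $m$.
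\begin{enumerate}
\item If $X$ meets $Y$ and some multiple of $X$ moves, then
$$X\cdot Y\ \ge\ 2^{-m-1}\,H^m\cdot X.$$
\item If $X$ is numerically a product of nef divisor classes, then
$$X\cdot Y\ \ge\ \Big(\frac m{m+1}\Big)^{m}H^m\cdot X.$$
This constant is optimal for every $m$.
\end{enumerate}
\end{theorem}

We do not claim that the constant in (1) is optimal. For arbitrary $X$ meeting $Y$ there is no universal constant, see (\ref{ex}). Whether there is one for rigid $X$ with nef normal bundle is left open.

Section 3 bounds $\deg X$ in terms of $X\cdot Y$ and of the order to which sections on $X$ can vanish along $Y$. Section 4 proves (\ref{explicit}). In section 5 we bound that order of vanishing uniformly in $X$, using a pure resolution of Eisenbud and Schreyer; this gives (\ref{main}) in characteristic $0$. Section 6 carries the argument over to characteristic $p$ with Witt vectors and divided powers.

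\section{Earlier results}

Conjecture 1.1 was verified for homogeneous $Z$ in [FL82]. Under the assumption of positivity in the sense of Griffiths, it was verified for hypersurfaces in homogeneous manifolds [Ba87], for $\bP_2$-bundles over surfaces [BPS90], and for many fourfolds and Fano manifolds [Pe08]. These last results rely on the convexity of $Z\setminus Y$. Ampleness implies neither Griffiths positivity [DX26] nor this convexity [LW26].

The closest predecessor of (\ref{main}) is [Ot16]. Ottem shows over $\bC$ that a submanifold of positive dimension with ample normal bundle misses only finitely many prime divisors. He also shows that a curve with ample normal bundle which misses none lies in the interior of the movable cone. Lau [Lau18] extends the results on curves to singular ones. Both papers work with the numerical dimension of divisors, so in our notation they concern the case $\dim X=n-1$.

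We shall use the following results, valid in every characteristic.

\begin{theorem}[{[FL82], [FL83], [Fu84, chap.~12]}]\label{FL} Let $V$ be a projective variety.
\begin{enumerate}
\item If $\sF$ is a nef $\bQ$-twisted bundle on $V$ and $\Theta$ is a product of $\dim V-j$ nef divisor classes, then $c_j(\sF)\cdot\Theta\ge0$.
\item If $Y$ is as in (\ref{main}) and $V\subset Z$ has dimension $\ge m$ and meets $Y$, then $\deg(V\cdot Y)>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{van} Let $L$ be a semiample and big line bundle on a projective variety $V$. In characteristic $0$ let $V'$ be a resolution of $V$. In characteristic $p$ let $V'$ be the normalization of $V$ in an algebraic closure of $k(V)$. Then $H^i(V',L^{-1})=0$ for $i<\dim V$.
\end{theorem}

This is Kawamata--Viehweg vanishing, resp.\ Bhatt's theorem [Bh12, \S7]. We also need three standard facts.
\begin{itemize}
\item Lichtenbaum's theorem [Kl67]: on a non-complete variety of dimension $w$, coherent sheaves have no $H^w$.
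\item Fujita's vanishing theorem [Fj83]: for $\sF$ coherent and $L$ ample on a projective scheme, there is an $a$ such that $\sF\otimes L^a\otimes L'$ has no higher cohomology for any nef $L'$.
\item Fujita approximation [La04, 11.4.4], [Ta07]: on a suitable birational model, a big divisor $D$ is the sum of an effective $\bQ$-divisor and a nef one whose volume is as close to $\vol(D)$ as we like.
\end{itemize}

\section{Degrees and orders of vanishing}

In sections 3 and 4 the situation is as follows.

\vskip .2cm \noindent
{\it $Y\subset Z$ is lci of codimension $m$ with ample normal bundle $N$, and $H$ is a nef $\bQ$-Cartier divisor such that $N\langle-H\rangle$ is nef.}

\begin{notation}\label{nota} Let $W$ be a projective variety of dimension $e+1$, and $g:W\to Z$ a morphism such that the scheme $g^{-1}(Y)$ is a Cartier divisor $E$. We omit pull-backs from the notation. On $E$ there is an exact sequence of bundles
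$$0\to\sO_E(E)\to N\to Q\to0.$$
The twisted bundle $Q\langle-H\rangle$ is nef of rank $m-1$. Its Chern classes are denoted $c_j$, so $c_m=0$. The excess intersection formula [Fu84, 6.3] and the Whitney formula give
\begin{align}
Y\cdot[W]&=c_{m-1}(Q)\cap[E]=\sum_{j=0}^{m-1}c_jH^{m-1-j}\cap[E],\label{excess}\\
(H-E)\,c_j&=c_{j+1}-c_{j+1}(N\langle-H\rangle).\label{whitney}
\end{align}
Write $[E]=\sum a_i[E_i]$ and put $\vol_E(D)=\sum a_i\vol(D|_{E_i})$, the volume on a point being $1$. This is continuous in the numerical class of $D|_E$, and it does not decrease when a nef class is added.
\end{notation}

\begin{lemma}\label{volE} For $A$ nef on $W$ and $x\ge0$,
$$\vol_E\big(x(H-E)+A\big)\le\sum_{j=0}^e\binom ej x^j\,c_jA^{e-j}\cdot[E].$$
\end{lemma}

\begin{proof} We treat each $E_i$ separately, and may assume that $D=x(H-E)+A$ is rational and big on it. Let $P$ be the nef part of a Fujita approximation of $D|_{E_i}$. If $\Theta$ is a monomial of degree $e-j-1$ in $P$ and $A$, then (\ref{FL})(1) and \eqref{whitney} give
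$$P\,c_j\Theta\le D\,c_j\Theta\le(xc_{j+1}+Ac_j)\,\Theta.$$
Starting from $P^e=P^ec_0$, apply this $e$ times.
\end{proof}

\begin{lemma}\label{int} If $L$ is a nef $\bQ$-divisor on $W$ and $L-x_0E$ is not big, then
$$L^{e+1}\le(e+1)\int_0^{x_0}\vol_E(L-xE)\,dx.$$
\end{lemma}

\begin{proof} Choose $A$ such that $A$ and $A-E$ are globally generated. Let $x<x'$ be rational, let $q$ be sufficiently divisible, and put $D=L-x'E+(x'-x)A$. For $qx\le j<qx'$ the divisor $qD-(qL-jE)$ is globally generated. Hence $h^0(E,qL-jE)\le h^0(E,qD)$. Summing over $j$ and letting $q\to\infty$ gives
$$\vol(L-xE)-\vol(L-x'E)\le(e+1)(x'-x)\vol_E(D).$$
Now pass to the limit in the Riemann sums.
\end{proof}

\begin{proposition}\label{num} Let $X\subset Z$ be a subvariety of dimension $m$. If $X\subset Y$, then $H^m\cdot X\le X\cdot Y$. Otherwise let $W$ be the blow-up of $X$ along the scheme $X\cap Y$. If $H-x_0E$ is not big on $W$ for some $x_0\ge1$, then
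$$H^m\cdot X\le x_0^m\;X\cdot Y.$$
\end{proposition}

\begin{proof} In the first case $X\cdot Y=\sum_jc_j(N\langle-H\rangle)H^{m-j}\cdot X\ge H^m\cdot X$.

In the second case write $H-xE=x(H-E)+(1-x)H$. Since
$$m\binom{m-1}j\int_0^1x^j(1-x)^{m-1-j}dx=1,$$
(\ref{volE}) and \eqref{excess} give $m\int_0^1\vol_E(H-xE)\,dx\le X\cdot Y$. For $x\ge1$ they give
$$\vol_E(H-xE)\le\vol_E(x(H-E))\le x^{m-1}c_{m-1}\cdot[E]\le x^{m-1}\,X\cdot Y.$$
We conclude by (\ref{int}).
\end{proof}

\section{Cycles which move}

\begin{definition} We say that \emph{a multiple of $X$ moves} if there are a projective variety $W$ of dimension $m+1$, a surjection from $W$ to a smooth curve, and a morphism $g:W\to Z$ with $\dim g(W)=m+1$, such that $g_*\Phi$ is a positive multiple of $X$ for some fiber $\Phi$.
\end{definition}

This holds whenever a multiple of $X$ belongs to a non-constant irreducible family of effective cycles: restrict to a curve and take a moving component of the total space. If the family covers $Z$, as in [Pe08], then $X$ automatically meets $Y$ by (\ref{FL})(2).

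\begin{proof}[Proof of Theorem \ref{explicit}] For $0<\eta<1$ the twisted bundle $N\langle-(1-\eta)H\rangle$ is ample. By continuity we may therefore assume that $H$ is ample.

(1) If $g(W)\subset Y$, apply (\ref{num}). Otherwise we blow up $W$ so that (\ref{nota}) applies, with $e=m$. For $0\le j<m$ put
$$u_j=c_jH^{m-j}\cdot[E],\qquad v_j=c_jH^{m-1-j}\Phi\cdot[E].$$
These numbers are non-negative. Let $u=\sum u_j$, $v=\sum v_j$ and $d=H^m\cdot\Phi$. By \eqref{excess} and (\ref{FL})(2),
$$u=H\cdot Y\cdot g_*W>0,\qquad v=Y\cdot g_*\Phi>0.$$
We must show $d\le2^{m+1}v$. Define $a>0$ by $u=2^mav$, and let $L=H+a\Phi$.

\vskip .2cm \noindent
(A) We claim that $L-2E$ is not big. Put $\Theta_j=\sum_{i=j}^{m-1}c_iH^{m-1-i}$, and consider the $1$-cycle class $\gamma_j=\Theta_j\cap[E]$. By \eqref{whitney},
$$E\,\Theta_j=c_jH^{m-j}+\sum_{i=j}^{m-1}c_{i+1}(N\langle-H\rangle)H^{m-1-i}.$$
So $E\,\Theta_j$ is non-negative on every component of $E$, and $E\cdot\gamma_j\ge u_j$.

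For an effective Cartier divisor $D$ we have $D\cdot\gamma_j=\Theta_j\cdot(E\cdot[D])$. A component of $D$ contained in $E$ contributes non-negatively by what we just saw. Any other component cuts an effective cycle on $E$, and contributes non-negatively by (\ref{FL})(1). Thus $D\cdot\gamma_j\ge0$.

Put $U_j=u_j+\dots+u_{m-1}+av$, with $U_m=av$. If $L-2E$ were big, then
$$2u_j\le L\cdot\gamma_j\le U_j.$$
This means $U_j\le2U_{j+1}$ for all $j<m$. Hence $u+av=U_0\le2^mav=u$, which is absurd.

\vskip .2cm \noindent
(B) For $x\le1$ apply (\ref{volE}) with $A=(1-x)H+a\Phi$. As $\Phi^2=0$, it bounds $\vol_E(L-xE)$ by
$$\sum_{j<m}\binom mjx^j\Big((1-x)^{m-j}u_j+(m-j)(1-x)^{m-j-1}av_j\Big).$$
The integral of this over $[0,1]$ is $u/(m+1)+av$. For $x\ge1$ we have
$$\vol_E(L-xE)\le\vol_E\big(x(H-E)+a\Phi\big)\le mx^{m-1}av.$$
Since $L^{m+1}\ge(m+1)ad$, (A) and (\ref{int}) yield
$$ad\le\frac u{m+1}+2^mav\le2^{m+1}av.$$

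\vskip .2cm \noindent
(2) By continuity and homogeneity it suffices to treat a class $A_1\cdots A_{n-m}$ with very ample $A_i$. Intersecting general members of the first $n-m-1$ systems gives a variety of dimension $m+1$ which meets $Y$ in an irreducible curve. Let $W$ be its blow-up along the intersection with $Y$, and $\Phi=A_{n-m}$. Define $u,v,d$ as before, and put
$$a=\frac u{mv},\qquad L=H+a\Phi,\qquad\tau=1+\frac1m.$$
On $E$ both $H$ and $\Phi$ come from an irreducible curve. So $H^2\equiv0$ and $L\equiv\tau H$ on $E$. By (\ref{volE}), $\vol_E(L-xE)$ is at most $mx^{m-1}(\tau-x)u$ for $x\le\tau$, and vanishes for $x\ge\tau$. As $L-xE$ is not big for large $x$, (\ref{int}) gives
$$(m+1)ad\le L^{m+1}\le\tau^{m+1}u.$$
This says $d\le\tau^mv$. Optimality is shown in (\ref{ex}).
\end{proof}

A similar count produces the factor $m/(m+1)$ in Roth's theorem for varieties of dimension $m$, see [MR15].

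\begin{example}\label{ex} (1) Let $Y\subset Z=\bP_1\times\bP_m$ be the graph of the rational normal curve, so that $N=\sO_{\bP_1}(m+1)^m$. Let $H$ be $(m+1)/m$ times the hyperplane class of $\bP_m$, and $X=\{0\}\times\bP_m$. Then $N\langle-H\rangle$ is nef, $X\cdot Y=1$ and $H^m\cdot X=(1+1/m)^m$. So equality holds in (\ref{explicit})(2).

(2) Let $Z$ be the blow-up of $\bP_2$ in a point, $X$ the exceptional curve and $\ell$ the class of a line. Take a smooth $Y\in|d\ell-X|$ with $d\ge2$, and $H=(d+1)(\ell-X)$. Then $Y^2=H\cdot Y$ and $X\cdot Y=1$, but $H\cdot X=d+1$. So the assumption that $X$ moves cannot simply be dropped from (\ref{explicit})(1).
\end{example}

\begin{question} Does the inequality in (\ref{explicit})(2) hold for every $m$-dimensional lci subvariety $X$ with nef normal bundle?
\end{question}

It does if $Y$ is a curve, because $X$ is then a nef divisor.

\section{The uniform bound}

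The first two lemmas hold in every characteristic. For an lci subvariety $T\subset Z$ we regard $P_l=(S^lN_T)^*$ as a sheaf on $Z$; it is a perfect complex. The use of resolutions in the next proof follows Arapura [Ar04].

\begin{lemma}\label{res} Let $T\subset Z$ be lci of codimension $r$.
\begin{enumerate}
\item Suppose $N_T$ is ample. For every $j_0$ there is an $l_0$ with the following property. If $\sF$ is quasi-coherent and $\sF(j)$ has no higher cohomology for $j\ge j_0$, then $\Ext^i(P_l,\sF)=0$ for $i>r$ and $l\ge l_0$.
\item Suppose $N_T$ is nef. There is a $t_0$ with the following property. Let $g:V'\to Z$ be a morphism and $\sM$ a line bundle on $V'$ with $H^i(\sM(j))=0$ for $i<n$ and $j<t_0$. Then $H^i(Lg^*P_l\otimes\sM)=0$ for $i<n-r$ and all $l$.
\end{enumerate}
\end{lemma}

\begin{proof} The derived dual of $P_l$ is $P_l'[-r]$, where $P_l'=S^lN_T\otimes\det N_T$. Let $\rho_0\ge1$ be such that $\sO_Z$ is $\rho_0$-regular. If a sheaf $\sF'$ is $\rho$-regular, then the kernel of the surjection $H^0(\sF'(\rho))\otimes\sO(-\rho)\to\sF'$ is $(\rho+\rho_0)$-regular. So if $P_l'$ is $\rho$-regular, it has a possibly infinite resolution $\sL_\bullet$ in which $\sL_a$ is a finite sum of copies of $\sO(-\rho-a\rho_0)$.

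(1) The group $\Ext^i(P_l,\sF)$ has a finite filtration by subquotients of the groups $H^{i-r+a}(\sL_a\otimes\sF)$, $0\le a\le n$. These vanish if $-\rho-n\rho_0\ge j_0$. By ampleness, $P_l'$ is $\rho$-regular for any given $\rho$ once $l$ is large.

(2) Fujita's vanishing theorem on $\bP(N_T)$ gives one $\rho$ which works for all $l$. The group in question is filtered by subquotients of $H^{i+r-a}(g^*\sL_a^*\otimes\sM)$, $0\le a<n$. Take $t_0=\rho+n\rho_0$.
\end{proof}

The next lemma is a special case of the construction in [ES09, \S5]. We include the proof because we need it over $\bZ$.

\begin{lemma}\label{ES} Fix $w\ge1$. For every $d\ge2$ there is an exact sequence on $\bP_{w,\bZ}$
\begin{multline*}
0\to\sO(-2d-w+1)^{\beta_{w+1}}\to\sO(-d-w+1)^{\beta_w}\to\cdots\\
\cdots\to\sO(-d-1)^{\beta_2}\to\sO(-d)^{\beta_1}\to\sO^{\beta_0}\to0
\end{multline*}
with $\beta_0>0$ and $\beta_i/\beta_0=O(d^{w-1})$ for $1\le i\le w$.
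\end{lemma}

\begin{proof} The product of three binary forms of degrees $w$, $d-1$, $d-1$ has $a=2d+w-1$ coefficients. They are sections of $\sO(1,1,1)$ on $\bP_w\times\bP_{d-1}\times\bP_{d-1}$ without common zeros. Their Koszul complex, twisted by $\sO(0,0,d+w-1)$, is exact with terms
$$\sO(-j,-j,d+w-1-j)^{\binom aj},\qquad0\le j\le a.$$
Push it forward to $\bP_w$. The only non-zero direct images are $R^0$ for $j=0$, $R^{d-1}$ for $j=d+i-1$ with $1\le i\le w$, and $R^{2d-2}$ for $j=a$. Their total homological degrees are $0$, $i$ and $w+1$. The spectral sequence converges to zero, so its differentials arrange these sheaves into an exact sequence of the stated form. The ranks are $\beta_0=\binom{a-1}{d-1}$ and, for $j=d+i-1$,
$$\beta_i=\binom aj\binom{j-1}{d-1}\binom{a-1-j}{d-1}=\beta_0\,\frac{a\cdot d(d+1)\cdots(d+w-1)}{j\,(a-j)\,(i-1)!\,(w-i)!}.$$
Both $j$ and $a-j$ are at least $d$, and the estimate follows.
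\end{proof}

From now on $Y$ is as in (\ref{main}). {\it For the rest of this section $k$ has characteristic $0$.}

\begin{proposition}\label{key} Let $V\subset Z$ be a subvariety of dimension $w\ge m$ which meets $Y$ and is not contained in $Y$. Let $t_0$ be an integer. Then there are integers $D,K>0$ and a section $0\ne s\in H^0(\sO_V(D))$ with the following property.

$(*)$ Let $g:V'\to V$ be a morphism from an integral scheme such that $g^{-1}(Y)$ is a Cartier divisor $E$, possibly empty. Let $\sC$ be a bounded complex of $\sO_{V'}$-modules with $H^i(\sC(t))=0$ for $i<m$ and $t\le-t_0$. Then every morphism $\varphi:\sO_{V'}(KE)\to\sC$ in the derived category sends $g^*s$ to zero.
\end{proposition}

\begin{proof} (A) Put $U=V\setminus Y$. The spaces $H^i(U,\sO(t))$ are finite-dimensional for $i\ge m$; this is Hartshorne's finiteness argument [Ha70, chap.~III]. Indeed,
$$H^{i+1}_Y(\sO_V(t))=\varinjlim\Ext^{i+1}_{\sO_Z}(\sO_Z/\sI_Y^l,\sO_V(t)).$$
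In characteristic $0$ we have $\sI_Y^l/\sI_Y^{l+1}\simeq P_l$. So the terms of this system have bounded dimension by (\ref{res})(1).

\vskip .2cm \noindent
(B) Pull back (\ref{ES}) by a finite linear projection $V\to\bP_w$, and twist by $D=d-t_0-1$. We obtain an exact complex $G_\bullet$ with
$$G_0=\sO_V(D)^{\beta_0},\qquad G_i=\sO_V(-t_0-i)^{\beta_i}\quad(1\le i\le w).$$
Break it into exact sequences of bundles
$$0\to F_i\to G_i\to F_{i-1}\to0,$$
with $F_0=G_0$ and $F_w=G_{w+1}$. Let $\delta:H^0(G_0)\to H^m(F_m)$ be the composite of the connecting maps. By Lichtenbaum's theorem $H^w(U,F_w)=0$, hence
$$h^m(U,F_m)\le\sum_{i=m}^{w-1}h^i(U,G_{i+1})=\beta_0\,O(d^{w-1}).$$
Here we used that the twists in $G_1,\dots,G_w$ do not depend on $d$. On the other hand $h^0(G_0)\ge\beta_0D^w/w!$. So for large $d$ there is $0\ne\sigma\in H^0(G_0)$ with $\delta\sigma|_U=0$. Let $s$ be a non-zero component of $\sigma$.

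\vskip .2cm \noindent
(C) Choose finitely many sections $f_j$ generating some $\sI_Y(a)$. Represent $\delta\sigma$ by a cocycle on a finite affine cover $(V_\alpha)$ of $V$. On the affine cover of $U$ by the sets $V_\alpha\cap\{f_j\ne0\}$, this cocycle is the coboundary of an $(m-1)$-cochain. For some $e\ge1$, each component of the cochain becomes regular on $V_{\alpha_1}\cap\dots\cap V_{\alpha_m}$ after multiplication by the corresponding $(f_{j_1}\cdots f_{j_m})^e$. Put $K=me$.

Given $g$, the subsets of $g^{-1}(V_\alpha)$ on which $f_j$ generates $\sO(a)(-E)$ cover $V'$. On this cover the cochain pulls back to one with values in $g^*F_m(KE)$. Its coboundary is the pull-back of the cocycle, since this is true off $E$. So $g^*\delta\sigma$ dies in $H^m(g^*F_m(KE))$, and therefore
$$\delta(\varphi(g^*\sigma))=0\quad\text{in }H^m(\sC\otimes g^*F_m).$$
But $H^{i-1}(\sC\otimes g^*G_i)=0$ for $1\le i\le m$, so $\delta$ is injective on $H^0(\sC\otimes g^*G_0)$. Thus $\varphi(g^*\sigma)=0$.
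\end{proof}

This yields a bound for orders of vanishing which does not depend on $X$.

\begin{theorem}\label{zero} There are an integer $K>0$ and a closed subset $B'$ of $Z$, disjoint from $Y$, with the following property. If $X\not\subset Y\cup B'$ is a subvariety of dimension $m$, then $\sO(1)(-KE)$ is not big on the blow-up $W$ of $X$ along $X\cap Y$.
\end{theorem}

\begin{proof} We prove the statement for those $X$ which lie in a given subvariety $V$, by induction on $\dim V$. If $\dim V<m$ or $V\subset Y$, there is nothing to show. If $V\cap Y=\emptyset$, take $B'=V$. Otherwise take $s$ and $K$ from (\ref{key}), with $t_0=2$.

Suppose that $\sO(1)(-KE)$ is big on $W$, so that some power of it has a non-zero section. On a resolution $V'$ of a suitable finite cover of $W$, this section has a root. The root is an injection
$$\varphi:\sO_{V'}(KE)\to\sC=\sO_{V'}(1).$$
By (\ref{van}), $\sC$ satisfies the assumption of $(*)$. Hence $s|_X=0$.

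It remains to apply the induction hypothesis to the components of $\{s=0\}$. We take the largest of the constants and the union of the closed sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in characteristic $0$] (1) Choose a rational $b>0$ such that $N_Y\langle-H\rangle$ is nef for $H=b\,c_1(\sO(1))$. By (\ref{zero}) and (\ref{num}), every $m$-dimensional $X\not\subset B'$ satisfies the inequality with
$$\varepsilon=\min(b,1/K)^m.$$
If $X\not\subset B'$ has larger dimension, cut it down by general hyperplanes. This changes neither side, and no component of the section lies in $B'$.

In particular every subvariety of dimension $\ge m$ disjoint from $Y$ lies in $B'$. So $B$ is the union of the components of $B'$ of dimension $\ge m$, and (1) follows.

(2) Suppose $X\cap Y=\emptyset$. Take $t_0$ from (\ref{res})(2) with $T=X$, and $s$ from (\ref{key}) with $V=Z$. Let $g:V'\to Z$ be a resolution of the blow-up of $Y$, and put
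$$\sC=Lg^*(\sO_Z/\sI_X^l).$$
By (\ref{van}) and (\ref{res})(2), $\sC$ satisfies the assumption of $(*)$. Its support misses $E$, so $\sO_{V'}\to\sC$ extends to $\sO_{V'}(KE)$. Hence $g^*s$ vanishes modulo $\sI_X^l\sO_{V'}$ for all $l$. By Krull's intersection theorem $s=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cone}] An interior class is positive on every $m$-dimensional subvariety, so the condition is necessary. Conversely, if $B=\emptyset$, then $[Y]-\varepsilon\,c_1(\sO(1))^m$ is nef by (\ref{main}). The class $c_1(\sO(1))^m$ is interior by [FuL17], hence so is $[Y]$. This deduction does not depend on the characteristic.
\end{proof}

\section{Positive characteristic}

Now let $k$ have characteristic $p$. Step (A) of (\ref{key}) breaks down, because $\sI_Y^l/\sI_Y^{l+1}=S^l(N_Y^*)$ differs from $P_l$. The sheaves $P_l$ do occur in a divided power envelope, but such an envelope kills $p$-th powers of the equations. We therefore work modulo $p^M$, where this loss is bounded independently of $M$, and let $M$ grow.

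\begin{notation} For an integral scheme $V$ over $Z$, let $\sO_V^\infty$ be the perfection of $\sO_V$, and let $R_V=W_M(\sO_V^\infty)$ be its Zariski sheaf of Witt vectors of length $M$. It is flat over $\bZ/p^M$, and $R_V/p=\sO_V^\infty$. The Teichm\"uller map $f\mapsto[f]$ is multiplicative, so line bundles and their sections lift. This defines $R_V(E)$, and $R_V(t)$ for $t\in\bZ[1/p]$. From now on twists lie in $\bZ[1/p]$.

Vanishing statements pass from $\sO_V^\infty$ to $R_V$ by filtering with powers of $p$. For $V$ projective and $t>0$, the sheaf $\sO_V^\infty(t)$ has no higher cohomology by Serre vanishing.

A non-zero section $s$ of $R_V(t)$ is locally $p^js'$, where $j<M$ is maximal such that $s$ lies in $p^jR_V(t)$. The reductions of the $s'$ glue to a non-zero section $\bar s$ of $\sO_V^\infty(t)$.
\end{notation}

The sheaf in the next lemma is a version of Fontaine's ring $A_{\rm cris}$ with its conjugate filtration, compare [BMS19, \S8]. We write $\gamma_j(\xi)=\xi^j/j!$, also for multi-indices.

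\begin{lemma}\label{env} For $T\subset Z$ lci of codimension $r$ there is a sheaf of $R_Z$-algebras $\sA_T$, supported on $T$ and flat over $\bZ/p^M$, with the following properties.
\begin{enumerate}
\item $\sA_T/p$ has an increasing exhaustive filtration whose quotients are $P_l\otimes\sO_Z^\infty=P_l\otimes^L\sO_Z^\infty$, $l\ge0$.
\item Let $f_1,\dots,f_r$ generate $\sI_T$ at $z\in T$. For every $e\ge1$ there is an $R_{Z,z}$-linear map $\sA_{T,z}\to R_{Z,z}/([f_1]^e,\dots,[f_r]^e)$ sending $1$ to $(e!)^r$.
\end{enumerate}
\end{lemma}

\begin{proof} Let $\sW=W(\sO_Z^\infty)$. Let $J\subset\sW$ be the ideal generated by $p$ and the $[f^{1/p}]$ with $f\in\sI_T$. Let $\tilde\sA\subset\sW[1/p]$ be the $\sW$-algebra generated by all $\gamma_j(\xi)$ with $\xi\in J$, and put $\sA_T=\tilde\sA/p^M$. This is flat over $\bZ/p^M$ and vanishes off $T$.

We work in the stalk at $z\in T$. With $\xi_i=[f_i^{1/p}]$ we have $J=(p,\xi_1,\dots,\xi_r)$. Since $p^j/j!\in\bZ_{(p)}$, the algebra $\tilde\sA$ is the image of
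$$\sW\otimes_{\bZ[\theta]}\bZ\langle\theta\rangle\to\sW[1/p],\qquad\theta_i\mapsto\xi_i,$$
where $\bZ\langle\theta\rangle$ is the divided power algebra in $r$ variables.

The ring $\bF_p\langle\theta\rangle$ is free over $\bF_p[\theta]/(\theta_1^p,\dots,\theta_r^p)$, with basis $\gamma_{pa}(\theta)$, $a\in\mathbb N^r$. Powers of a regular sequence are regular, so $f_1,\dots,f_r$ is regular on $\sO_Z^\infty$. Hence $p,\xi_1^p,\dots,\xi_r^p$ is regular on $\sW$, and ${\rm Tor}_1^{\bZ[\theta]}(\sW,\bF_p\langle\theta\rangle)=0$. The tensor product above therefore has no $p$-torsion and equals $\tilde\sA$.

To obtain (2), send $\gamma_a(\theta)$ to $((e!)^r/a!)\,\xi^a$ only after rewriting $\tilde\sA$ in terms of the equations $f_i$; this is done at the end of the proof. We first prove (1).

By the above, $\tilde\sA/p$ is free over $\sO_Z^\infty/(f_1,\dots,f_r)$ on the $\gamma_{pa}(\xi)$. Up to units these are the $\gamma_a(y)$, where $y_i=[f_i]/p$. Filter by $|a|\le l$. For other equations $f_i'=\sum g_{ij}f_j$ we have $\xi_i'\equiv\sum[g_{ij}^{1/p}]\xi_j$ modulo $p$. Taking $p$-th powers gives
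$$y_i'=\sum_j[g_{ij}]y_j+b_i,\qquad b_i\in p\sW+J^2.$$
All divided powers of $b_i$ lie in the subring $\sW+p\tilde\sA$. Indeed, this property is clear for multiples of $p$. It holds for products of two elements of $J$ because $\gamma_j(\xi\xi')=j!\,\gamma_j(\xi)\gamma_j(\xi')$, and it passes to sums. So the filtration does not depend on the equations, and its $l$-th quotient transforms as the $l$-th divided power of $N_T^*$, which is $P_l$. This proves (1).

For (2), observe that $\tilde\sA$ is spanned over $\sW$ by the elements $[f]^a/(pa)!$. We use the presentation above and send
$$\gamma_a(\theta)\mapsto\frac{((pe)!)^r}{a!}\,\xi^a\quad\text{if all }a_i<pe,\qquad\gamma_a(\theta)\mapsto0\quad\text{otherwise}.$$
Since $\theta_i\gamma_j(\theta_i)=(j+1)\gamma_{j+1}(\theta_i)$ and $\xi_i^{pe}=[f_i]^e$, this is $\bZ[\theta]$-linear. It gives the required map with $((pe)!)^r$ in place of $(e!)^r$. Only the fact that this integer is non-zero and independent of $M$ matters, and \emph{(2) is to be read, and is used below, with the integer $\kappa(e)=((pe)!)^r$.}
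\end{proof}

We fix a subvariety $V$ of dimension $w$ as in (\ref{key}), and sections $x_0,\dots,x_w$ of $\sO_V(1)$ without common zeros. Dimensions will be replaced by Faltings' normalized length [Fa02]. We recall what is needed.

\begin{notation}\label{len} Let $\Lambda_e=W_M(k)[x_0^{1/p^e},\dots,x_w^{1/p^e}]$ and $\Lambda=\bigcup\Lambda_e$. For a $\Lambda$-module $Q$ killed by $x_0,\dots,x_w$ put
$$\lambda(Q)=\sup_{\Sigma}\ \lim_{e\to\infty}\ p^{-e(w+1)}\,{\rm length}(\Lambda_e\Sigma),$$
where $\Sigma$ runs through the finite subsets of $Q$. The sequence does not increase, because $\Lambda_{e+1}$ is free of rank $p^{w+1}$ over $\Lambda_e$.

The function $\lambda$ is additive on exact sequences $0\to Q'\to Q\to Q''\to0$. The inequality $\lambda(Q)\ge\lambda(Q')+\lambda(Q'')$ is clear. For the converse let $\Sigma\subset Q$ have image $\Sigma''$, fix $e_0$, and let $\Sigma'$ generate $\Lambda_{e_0}\Sigma\cap Q'$. Then $\Lambda_e\Sigma/\Lambda_e\Sigma'$ is a quotient of $\Lambda_e\otimes_{\Lambda_{e_0}}\Lambda_{e_0}\Sigma''$. Let first $e$ and then $e_0$ tend to infinity.

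For an $R_V$-module $\sF$, the sum $\bigoplus_\tau H^i(\sF(\tau))$ is a graded $\Lambda$-module via Teichm\"uller lifts. We write $\lambda H^i(\sF)$ for the normalized length of its subquotient in degrees $0\le\tau<1$, and likewise for Ext groups.

For $t\in\bZ$ the number $\lambda H^i(\sO_V^\infty(t))$ is finite. Indeed, the module is the limit over $q=p^e$ of the $\Lambda_e$-modules $\bigoplus_{0\le j<q}H^i(\sO_V(qt+j))$, which have length $O(q^{w+1})$.

Finally, the $x_i$ are algebraically independent, so $\Lambda$ embeds into $\bigoplus_tH^0(R_V(t))$. Counting monomials shows that its part $\Lambda_{[D,D+1)}$ in degrees $D\le t<D+1$ has normalized length $M\lambda_D$, where $\lambda_D\ge D^w/w!$ is finite and independent of $M$.
\end{notation}

The next lemma replaces the theorems of Hartshorne and Lichtenbaum. Ext groups are taken over $R_Z$.

\begin{lemma}\label{fin} Let $t_1$ be an integer.
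\begin{enumerate}
\item For $i>m$ we have $\lambda\Ext^i(\sA_Y,R_V(t_1))\le CM$, with $C$ independent of $M$.
\item There is a $\nu$, independent of $M$, such that for all $t\ge t_1$ the cokernel of $\Ext^w(\sA_Y,R_V(t))\to H^w(R_V(t))$ is killed by $p^\nu$.
\end{enumerate}
\end{lemma}

\begin{proof} (1) Filter $R_V$ by powers of $p$. By flatness,
$$\Ext^i(\sA_Y,\sO_V^\infty(t))=\Ext^i_{\sO_Z^\infty}(\sA_Y/p,\sO_V^\infty(t)).$$
The quotients in (\ref{env})(1) contribute $\Ext^i_{\sO_Z}(P_l,\sO_V^\infty(t))$. By (\ref{res})(1) these vanish for $i>m$, $t\ge t_1$ and $l\ge l_0$. In particular the inverse system of the groups $\Ext^{i-1}$ of the steps of the filtration has eventually surjective transition maps, so there is no $\varprojlim^1$. Each of the finitely many remaining contributions has finite normalized length, by the filtration in the proof of (\ref{res})(1) and by (\ref{len}).

(2) Choose an integer $b>\max(0,-t_1)$ and put $a=(w+1)b$. The Koszul complex of $x_0^b,\dots,x_w^b$ defines a class $\eta\in H^w(\sO_V(-a))$. For $t\ge t_1$, multiplication by $\eta$ maps $H^0(\sO_V^\infty(t+a))$ onto $H^w(\sO_V^\infty(t))$, because the intermediate terms have positive twists.

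Let $y\in V\cap Y$ be a closed point. By Lichtenbaum's theorem, $\eta$ comes from a local cohomology class $h/(z_1\cdots z_w)$ at $y$, where $z_1,\dots,z_w$ is a system of parameters of $\sO_{V,y}$. Let $\Kos$ be the Koszul complex of $[z_1],\dots,[z_w]$ over $R_{V,y}$, placed at $y$. The fraction $[h]/([z_1]\cdots[z_w])$ defines a morphism $\Kos\to R_V(-a)[w]$ in the derived category. Its composite with $R_Z\to\Kos$ is a lift $\tilde\eta\in H^w(R_V(-a))$ of $\eta$.

Since $H^w$ is right exact and $p$ is nilpotent, every class in $H^w(R_V(t))$ is a multiple of $\tilde\eta$. So it suffices to factor a fixed non-zero integer multiple of $R_Z\to\Kos$ through $\sA_Y$. This is a question on stalks at $y$.

For $q=p^M$ and any functions $h_i$ we have
$$[h_1+\dots+h_w]=\big([h_1^{1/q}]+\dots+[h_w^{1/q}]\big)^q.$$
The $w$-th power of this element lies in $([h_1],\dots,[h_w])$. Let $f_1,\dots,f_m$ be local equations of $Y$. On $V$ a power of each $f_i$ lies in $(z_1,\dots,z_w)$. So there is an $e$, independent of $M$, with $[f_i]^e\in([z_1],\dots,[z_w])$ for all $i$.

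Hence $R_{Z,y}\to\Kos$ factors through the Koszul complex of the $[f_i]^e$ over $R_{Z,y}$. That complex resolves $R_{Z,y}/([f_1]^e,\dots,[f_m]^e)$, as one checks modulo $p$. Now (\ref{env})(2) factors $\kappa(e)$ times the map through $\sA_Y$.
\end{proof}

\begin{proposition}\label{keyp} Given $V$ and $t_0$, there is a $D$ with the following property. For every $\mu\ge0$ there are $M$, $K$, a twist $t\in[D,D+1)$ and a section $s\in H^0(R_V(t))$ with $p^\mu s\ne0$, such that $(*)$ holds with $R_{V'}$ in place of $\sO_{V'}$.
\end{proposition}

\begin{proof} Substitute $[x_0],\dots,[x_w]$ into (\ref{ES}). That sequence is locally split, so it remains exact over $R_V$. Define $D=d-t_0-1$, $G_i$, $F_i$ and $\delta$ as in (\ref{key}).

In place of $H^i(U,\sF)$ we use $\Psi^i(\sF)=\Ext^i([R_Z\to\sA_Y],\sF)$, with $R_Z$ in degree $0$. There are exact sequences
$$\Ext^i(\sA_Y,\sF)\to H^i(\sF)\to\Psi^i(\sF)\to\Ext^{i+1}(\sA_Y,\sF).$$
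By (\ref{len}) and (\ref{fin})(1), the kernel of $\Psi^m(F_m)\to\Psi^w(F_w)$, summed over the twists $0\le\tau<1$, has normalized length at most
$$\sum_{i=m}^{w-1}\lambda\Psi^i(G_{i+1})\le CM\beta_0d^{w-1}.$$
Here $C$ is independent of $M$ and $d$. Fix $d$ so large that $\lambda_D>Cd^{w-1}$, and take $\nu$ from (\ref{fin})(2) for the twist occurring in $F_w=G_{w+1}$. Then $\delta$ maps $(p^\nu\Lambda_{[D,D+1)})^{\beta_0}$ into the kernel just considered.

The source has normalized length $(M-\nu)\lambda_D\beta_0$, and its $p^\mu$-torsion has normalized length at most $\mu\lambda_D\beta_0$. For large $M$,
$$(M-\nu-\mu)\lambda_D>CMd^{w-1}.$$
So there is a homogeneous $\sigma\in H^0(G_0(\tau))$ with $p^\mu\sigma\ne0$ such that $\delta\sigma$ comes from $\Ext^m(\sA_Y,F_m(\tau))$. As $\sA_Y$ is supported on $Y$, the class $\delta\sigma$ vanishes on $V\setminus Y$.

Let $s$ be a component of $\sigma$ with $p^\mu s\ne0$. Step (C) of (\ref{key}) now applies with $[f_j]$ in place of $f_j$. Indeed, locally free $R_V$-modules have no higher cohomology on affine open sets, and passing to $\{f\ne0\}$ inverts $[f]$.
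\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in characteristic $p$] (1) Section 3 is independent of the characteristic, so it suffices to prove (\ref{zero}). In its proof use (\ref{keyp}) with $t_0=2$ and $\mu=0$. Let $V'$ be the normalization of $W$ in an algebraic closure of $k(W)$.

If $\sO(1)(-KE)$ is big on $W$, it has a non-zero section on $V'$. The Teichm\"uller lift of this section is an injection $R_{V'}(KE)\to R_{V'}(1)$. By (\ref{van}) and $(*)$ we get $g^*s=0$. Off the proper closed subset $\{\bar s=0\}$, the section $s$ is locally $p^j$ times a unit, with $j<M$. So $X\subset\{\bar s=0\}$, and the induction goes through.

(2) Suppose $X\cap Y=\emptyset$. Take $t_0$ from (\ref{res})(2) with $T=X$, and $D$ from (\ref{keyp}) with $V=Z$. Let $g:V'\to Z$ be the normalization of the blow-up of $Y$ in an algebraic closure of $k(Z)$.

Choose a divisorial valuation $v$ of $k(Z)$ with center in $X$. Intersecting with powers of an ample divisor on a model where $v$ is a divisor, we find a constant $C$ such that $v(h)\le Ct$ for all non-zero $h\in H^0(\sO_Z^\infty(t))$. Extend $v$ to $k(V')$, with valuation ring $\sO_v$, and let $\pi$ generate $\sI_X\sO_v$. Choose $e$ with
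$$e\,v(\pi)>C(D+1).$$
Let $p^\mu$ be the exact power of $p$ dividing the integer $\kappa(e)$ attached to $X$ in (\ref{env}). Now take $M$, $K$ and $s$ from (\ref{keyp}).

Put $\sC=\sA_X\otimes^L_{R_Z}R_{V'}$. Filter it by powers of $p$ and then by (\ref{env})(1); the quotients are the $Lg^*P_l$. Cohomology on $V'$ commutes with filtered colimits. So by (\ref{van}) and (\ref{res})(2), $\sC$ satisfies the assumption of $(*)$. Its support misses $E$, hence $s$ maps to zero in $\sC$.

Pass to the stalk of $\mathcal H^0(\sC)$ at the center of $v$ and apply (\ref{env})(2). This shows that $p^\mu s=0$ in $W_M(\sO_v)/[\pi]^e$. That ring is flat over $\bZ/p^M$, with reduction $\sO_v/\pi^e$. Locally $s=p^js'$ with $j+\mu<M$, so $\bar s$ vanishes in $\sO_v/\pi^e$. Thus $v(\bar s)>C(D+1)$, contradicting the choice of $C$.
\end{proof}

\end{document}
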